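\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Quadrupole formula for the Einstein-Klein-Gordon equations]
{Justification of the quadrupole formula\\ for the Einstein-Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

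\begin{abstract}
Einstein's quadrupole formula predicts the gravitational waves of a slowly moving source from its Newtonian mass density. We prove it for a massive scalar field that moves under its own gravity. Given any Schwartz solution of the Schr\"odinger-Poisson system and any finite time interval, we solve the Einstein-Klein-Gordon equations for large values of the speed of light $c$. In the wave zone, the transverse traceless part of the metric and its time derivative agree pointwise with the quadrupole field, which has size $c^{-5}$, up to an error $\cO(c^{-6}\log c)$. The luminosity formula follows. The Newtonian solution need not be small or symmetric. The proof combines normal form transformations and a corrected energy with estimates on backward light cones.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The quadrupole formula \cite{Ei} is the basic link between the motion of an isolated system and the gravitational waves that it emits. It states that a slowly moving source with mass density $\rho$ produces, at a distance $r=|x|$ of a wavelength or more, the strain and the luminosity
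\begin{equation}\label{formula}
g_{ij}^{TT}\approx\frac{2G}{c^{4}r}\ddot Q_{ij}^{TT}\Big(t-\frac rc\Big),\qquad
\mathcal P\approx\frac{G}{5c^{5}}\big|\dddot Q^{\circ}\big|^{2},\qquad
Q_{ij}=\int_{\R^3}\rho\,x_ix_j\,dx .
\end{equation}
For a symmetric matrix $S$, we write $S^\circ$ for its trace-free part and $S^{TT}=PSP-\frac12P\operatorname{tr}(PS)$, where $P=\mathrm{Id}-x\otimes x/r^2$. In this paper we derive \eqref{formula} from the Cauchy problem for the Einstein-Klein-Gordon equations
\begin{equation}\label{EKG}
\begin{cases}
\mathrm{Ein}(g)_{\mu\nu}=\p_\mu\phi\cdot\p_\nu\phi-\frac12g_{\mu\nu}\big(g^{\alpha\beta}\p_\alpha\phi\cdot\p_\beta\phi+c^2|\phi|^2\big),\\
\Box_g\phi=c^2\phi .
\end{cases}
\end{equation}
Here $x^0=ct$, $x\in\R^3$, $\mathrm{Ein}$ is the Einstein tensor, and $\phi$ takes values in $\R^n$. The cases $n=1,2$ are the real and the complex scalar field. The particle mass, $\hbar$ and $8\pi G$ are set equal to one, and the coupling constant is absorbed in $\phi$. For large $c$, the wave packet ansatz
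\[
\phi=\sqrt2\,c^{-2}\Re\big(A(t,x)e^{-ic^2t}\big)+\cO(c^{-4}),\qquad A(t,x)\in\mathbb C^n,
\]
leads formally to the Schr\"odinger-Poisson system \cite{RB,GG}
\begin{equation}\label{SP}
i\p_tA=-\tfrac12\Delta A+\Phi A,\qquad \Delta\Phi=4\pi G|A|^2=\tfrac12|A|^2 .
\end{equation}
This is the Newtonian model of boson stars, with density $\rho=|A|^2$. From now on $Q$ is the moment in \eqref{formula} of this density.

We first review earlier work. Einstein obtained \eqref{formula} in the linearized theory. That argument does not apply to a source that moves under its own gravity, because the quadratic terms of the field equations then contribute to the wave as much as the matter stress does. Landau and Lifshitz \cite{LL} included these terms formally. Ehlers, Rosenblum, Goldberg and Havas \cite{ERGH} pointed out that no satisfactory derivation was available, which started the so-called quadrupole formula controversy. Systematic derivations followed, among them those of Damour \cite{Da}, Futamase and Schutz \cite{FS} and Winicour \cite{Wi}; see the review \cite{Bl}. They settle the question at the level of formal expansions, but they do not prove that exact solutions have these expansions.

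On the rigorous side, Lottermoser \cite{Lo} solved the constraint equations for large $c$. Rendall \cite{Re} proved the Newtonian limit for collisionless matter. Oliynyk \cite{O1,O2} proved the Newtonian limit and the first post-Newtonian expansion for perfect fluids. These theorems do not resolve the radiation field. The closest result on radiation is that of Bauer, Kunze, Rein and Rendall \cite{BKRR}, who proved multipole formulas for the Vlasov-Maxwell and Vlasov-Nordstr\"om systems. In both systems the field is governed by the flat wave operator. For scalar fields on flat spacetime, nonrelativistic limits are studied in \cite{BMS,MN} and recently in \cite{BLZ}. The stability theorems for Minkowski space \cite{LM,IP} concern \eqref{EKG} with data that are small in weighted norms, which excludes the present regime. To our knowledge, \eqref{formula} has not been proved for solutions of the Einstein equations with a self-gravitating source, for any matter model.

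Our starting point is the method by which Liu and Pu \cite{LP} justified the NLS approximation for the ion Euler-Poisson equation. They apply normal forms to one part of the error, leave the other part untransformed, and correct its energy instead. Their method builds on the normal forms of Shatah \cite{Sh}, on Schneider's treatment of the resonance at wave number zero \cite{Sc}, and on the modified energies of \cite{HITW,Du}. For \eqref{EKG} the difficulties are the following.
\begin{enumerate}
\item The system is quasilinear and must be solved for $0\le x^0\le cT$.
\item The quadratic matter terms are resonant at frequency zero. They also contain an oscillating pressure that is $c^2$ times the stress generating the wave.
\item The wave has size $c^{-5}$, while the Newtonian field has size $c^{-2}$.
\item The initial data emit a spurious burst, whose time derivative is in general much larger than that of the wave, and this burst scatters off the Newtonian field.
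\end{enumerate}

We use harmonic coordinates, that is, $\p_\nu\fg^{\mu\nu}=0$ with $\fg^{\mu\nu}=\sqrt{|g|}\,g^{\mu\nu}$. In these coordinates the data of $\phi$ and $\fg^{ij}$ are free, and the constraints determine the rest. At $t=0$ we prescribe
\begin{equation}\label{data}
\begin{gathered}
c^2\phi=\sqrt2\Re A_0+c^{-2}f_1,\qquad \p_t\phi=\sqrt2\Im A_0+c^{-2}f_2,\\
\big(1,\p_0\big)\big(\delta^{ij}-\fg^{ij}-\tfrac12\delta^{ij}|\phi|^2\big)=c^{-4}\big(f_3^{ij},f_4^{ij}\big).
\end{gathered}
\end{equation}
The functions $f_1,\dots,f_4$ are real, $f_3$ and $f_4$ are symmetric, and all four may be taken to be zero. For $0<2t_0<T$, the wave zone is
\[
\cW=\{(t,x):\ t\le T,\ \ t_0\le r/c\le t-t_0\}.
\]
Our main result is the following.

\begin{theorem}\label{main}
Let $A_0\in\cS(\R^3,\mathbb C^n)$, let $A$ solve \eqref{SP} with $A(0)=A_0$, and let $0<2t_0<T$. Let $\mathfrak B$ be a bounded set of Schwartz functions. Then there are $c_0,C>0$ with the following property. For all $c\ge c_0$ and all $f_1,\dots,f_4$ with components in $\mathfrak B$, the equations \eqref{EKG} have a solution in harmonic coordinates on $\{0\le t\le T\}\times\R^3$ with the data \eqref{data}, and
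\begin{equation}\label{mainest}
\sup_{\cW}\Big|\p_t^l\Big(\delta^{ij}-\fg^{ij}-\frac{2G}{c^4r}\ddot Q_{ij}\Big(t-\frac rc\Big)\Big)\Big|\le C\,\frac{\log c}{c^{6}},\qquad l=0,1 .
\end{equation}
\end{theorem}

We measure the luminosity by Isaacson's flux \cite{Is},
\[
\mathcal P(t,r)=\frac{c^3r^2}{32\pi G}\int_{\mathbb S^2}\big|\p_tg^{TT}(t,r\omega)\big|^2d\omega .
\]

\begin{corollary}\label{cor}
For these solutions the following hold.

{\rm(a)} Uniformly in $\cW$, and for $l=0,1$,
\begin{align*}
\p_t^lg_{ij}^{TT}&=\frac{2G}{c^4r}\,\p_t^l\ddot Q_{ij}^{TT}(t-r/c)+\cO(c^{-6}\log c),\\
\mathcal P(t,r)&=\frac{G}{5c^5}\big|\dddot Q^\circ(t-r/c)\big|^2+\cO(c^{-6}\log c).
\end{align*}

{\rm(b)} As $c\to\infty$, the curvature components $c^7\p_t^2R_{0i0j}(t,cX)$ converge in the sense of distributions on $\{t<T,\ t_0<|X|<t-t_0\}$. The limit is
\[
-\frac{G}{|X|}\,\p_t^6Q^{TT}_{ij}(t-|X|)
\]
plus explicit terms that are linear in the derivatives of $Q$ at $t-|X|$, with coefficients homogeneous in $X$ of degree at most $-2$.
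\end{corollary}

\begin{remark}
The main term in \eqref{mainest} has size $c^{-5}$ in $\cW$. The next multipoles are expected at order $c^{-6}$, so the rate should be optimal up to the logarithm. Since $A_0$ and $T$ are arbitrary, the source may be strongly self-gravitating in the Newtonian sense and may be followed over any fixed number of dynamical times. Part {\rm(b)} shows that the wave is not a coordinate effect. The two time derivatives there remove the Coulomb field.
\end{remark}

\begin{remark}
The decay of $f_3,f_4$ expresses the absence of incoming radiation, and the condition $t-r/c\ge t_0$ lets the initial burst pass. The theorem concerns distances of an arbitrary fixed number of wavelengths. We do not reach null infinity, and we do not treat the reaction of the radiation on the source.
\end{remark}

In Section 2 we write down the reduced equations, construct the approximation and estimate its residual. Section 3 describes the strategy. Section 4 contains the normal form transformation and the treatment of the resonant components. In Section 5 we estimate the error, first in Sobolev norms and then in the wave zone.

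\textbf{Notation}. We put $\ep=1/c$ and $\tau=x^0=t/\ep$, so that $\p_0=\ep\p_t$. The spacetime gradient is $\p=(\p_0,\nabla)$, the Minkowski metric is $\eta$, and $\Box=-\p_0^2+\Delta$. The dot product on $\mathbb C^n$ is bilinear, and $\jb x=(1+|x|^2)^{1/2}$. Implicit constants depend only on $A_0,T,t_0,\mathfrak B$ and the number of derivatives. The symbol $\cO_\cS(\ep^m)$ denotes $\ep^m$ times a function that is bounded in $\cS(\R^3)$, uniformly for $t\in[0,T]$.

We fix $s=6$. For $l\ge3$, $X^l$ is the space of $f\in L^6$ with $\|f\|_{X^l}=\|\nabla f\|_{H^{l-1}}<\infty$. It is an algebra, it embeds in $W^{l-2,\infty}$, and it acts by multiplication on $H^m$ for $0\le m\le l$. With $I=(-\Delta)^{-1}$ and $|a|\le l$, we have the standard bounds
\begin{equation}\label{tools}
\begin{gathered}
\|IF\|_{X^{l+1}}\lesssim\|F\|_{L^1\cap H^{l-1}},\qquad \|I\nabla F\|_{X^{l+1}}\lesssim\|F\|_{H^l},\\
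\|[\nabla^a,f]F\|_{L^2}\lesssim\|f\|_{X^l}\|F\|_{H^{l-1}} .
\end{gathered}
\end{equation}
Finally, $M_\sigma F(x)$ is the mean of $F$ over the sphere $|y-x|=\sigma$. As in \cite{Jo}, we use that for radial $F$
\begin{equation}\label{mean}
\sigma M_\sigma F(x)=\frac1{2r}\int_{|r-\sigma|}^{r+\sigma}\lambda F(\lambda)\,d\lambda,
\qquad\text{so that}\qquad
M_\sigma\jb{\cdot}^{-4}(x)=\frac1{\jb{\sigma-r}^2\jb{\sigma+r}^2}.
\end{equation}

\section{\textbf{Derivation of the approximation and estimates for the residual}}

We set
\[
\fg^{\mu\nu}=\eta^{\mu\nu}-\ep^2h^{\mu\nu},\qquad \phi=\ep^2u,\qquad v=\ep\p_0u,\qquad \cL=\fg^{\alpha\beta}\p_\alpha\p_\beta=\Box-\ep^2h^{\alpha\beta}\p_\alpha\p_\beta .
\]
Under the gauge condition
\begin{equation}\label{gauge}
\p_\nu h^{\mu\nu}=0,
\end{equation}
the equations \eqref{EKG} take the Landau-Lifshitz form (see \cite[Section 2]{Bl})
\begin{align}
\cL u&=\ep^{-2}\sqrt{|g|}\,u,\label{KG}\\
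\cL h^{\mu\nu}&=-\Theta^{\mu\nu}-\ep^2\Lambda^{\mu\nu}.\label{wave}
\end{align}
The matter term is
\[
\Theta^{\mu\nu}=2\ep^2\fg^{\mu\alpha}\fg^{\nu\beta}\p_\alpha u\cdot\p_\beta u-\fg^{\mu\nu}L,\qquad
L=\ep^2\fg^{\alpha\beta}\p_\alpha u\cdot\p_\beta u+\sqrt{|g|}\,|u|^2,
\]
and the gravitational term is
\begin{align*}
\Lambda^{\mu\nu}={}&\p_\alpha h^{\mu\beta}\p_\beta h^{\nu\alpha}
+\tfrac12g^{\mu\nu}g_{\alpha\beta}\p_\lambda h^{\alpha\gamma}\p_\gamma h^{\beta\lambda}
+g_{\alpha\beta}g^{\lambda\gamma}\p_\lambda h^{\mu\alpha}\p_\gamma h^{\nu\beta}\\
&-g^{\mu\alpha}g_{\beta\gamma}\p_\lambda h^{\nu\gamma}\p_\alpha h^{\beta\lambda}
-g^{\nu\alpha}g_{\beta\gamma}\p_\lambda h^{\mu\gamma}\p_\alpha h^{\beta\lambda}\\
&+\tfrac18(2g^{\mu\alpha}g^{\nu\beta}-g^{\mu\nu}g^{\alpha\beta})(2g_{\lambda\gamma}g_{\theta\zeta}-g_{\gamma\theta}g_{\lambda\zeta})\p_\alpha h^{\lambda\zeta}\p_\beta h^{\gamma\theta}.
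\end{align*}
All coefficients are analytic functions of $\ep^2h$ near zero. In particular,
\begin{equation}\label{det}
\sqrt{|g|}=1+\tfrac12\ep^2(h^{00}-h^{mm})+\cO(\ep^4|h|^2).
\end{equation}

We sort the first derivatives of $h$ by the parity of the number of indices equal to $0$:
\[
\p h_{\rm ev}=(\nabla h^{00},\p_0h^{0i},\nabla h^{ij}),\qquad \p h_{\rm odd}=(\p_0h^{00},\nabla h^{0i},\p_0h^{ij}).
\]
For $g=\eta$, every monomial in $\Lambda^{ij}$ contains an even number of zero indices. Hence
\begin{equation}\label{parity}
\Lambda^{ij}=\Lambda^{ij}_{\rm ev}(\p h_{\rm ev})+\Lambda^{ij}_{\rm odd}(\p h_{\rm odd})+\ep^2\Lambda_3^{ij}.
\end{equation}
The first two terms are quadratic forms with constant coefficients. The term $\Lambda_3$ is a sum of products $h\,\p h\,\p h$ with coefficients analytic in $\ep^2h$. If $\nabla h^{00}$ is the only nonzero derivative, then only the last line of $\Lambda^{ij}$ contributes, and
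\begin{equation}\label{Lev}
\Lambda_{\rm ev}^{ij}(\nabla h^{00},0,0)=\tfrac14\p_ih^{00}\p_jh^{00}-\tfrac18\delta_{ij}|\nabla h^{00}|^2 .
\end{equation}

We turn to the Newtonian solution, for which $\Phi=-\frac12I|A|^2$. Define
\[
J=\Im(\overline A\cdot\nabla A),\qquad \beta=2IJ,\qquad
\Sigma_{ij}=2\Re(\p_iA\cdot\p_j\overline A)+4\p_i\Phi\,\p_j\Phi-2\delta_{ij}|\nabla\Phi|^2 .
\]

\begin{lemma}\label{LSP}
The solution $A$ belongs to $C^\infty([0,T],\cS)$. For all $l$ and $a$,
\begin{equation}\label{decay}
|\p_t^l\nabla^a(\Phi,\beta)|\lesssim\jb x^{-1-|a|},\qquad |\p_t^l\nabla^a\Sigma|\lesssim\jb x^{-4}.
\end{equation}
Moreover, $\ddot Q_{ij}=\int\Sigma_{ij}\,dx$.
\end{lemma}

\begin{proof}
The first assertion is classical (see \cite{GV}), and we recall the argument. Hardy's inequality gives $\|\Phi\|_{L^\infty}\lesssim\|A\|_{L^2}\|\nabla A\|_{L^2}$, so the conserved mass and energy bound $A$ in $H^1$. For $l\ge2$ we have $\|\nabla^m\Phi\|_{L^\infty}\lesssim\|A\|_{H^{l-1}}^2$ if $1\le m<l$, and $\|\nabla^l\Phi\|_{L^3}\lesssim\|A\|_{H^{l-1}}^2$. Therefore $\frac d{dt}\|A\|_{H^l}\lesssim\|A\|_{H^{l-1}}^3$, and all Sobolev norms are bounded on $[0,T]$. All derivatives of $\Phi$ are then bounded, and Gronwall's inequality applies to $\sum_{|a|+|b|\le l}\|x^b\nabla^aA\|_{L^2}$. The equation gives the time derivatives. Since $\Phi$ and $\beta$ are Coulomb potentials of Schwartz functions, \eqref{decay} follows.

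From \eqref{SP} and $|A|^2\p_i\Phi=\p_j(2\p_i\Phi\,\p_j\Phi-\delta_{ij}|\nabla\Phi|^2)$ we obtain
\[
\p_t|A|^2=-\operatorname{div}J,\qquad \p_tJ_i=-\tfrac12\p_j\Sigma_{ij}+\tfrac14\p_i\Delta|A|^2 .
\]
Two integrations by parts, justified by \eqref{decay}, give the formula for $\ddot Q$.
\end{proof}

The approximation of the scalar field is
\[
u_A=\sqrt2\Re\big(Ae^{-it/\ep^2}\big),\qquad v_A=\ep\p_0u_A=\sqrt2\Im\big(Ae^{-it/\ep^2}\big)+\cO_\cS(\ep^2).
\]
Its stress has the oscillating part $\Re(e^{-2it/\ep^2}q)$, where $q_{ij}=2\p_iA\cdot\p_jA$. We put
\[
k_*=-\tfrac14\ep^2\Re\big(e^{-2it/\ep^2}q\big).
\]

\begin{lemma}\label{Lres}
We have
\begin{gather}
(\Box-\ep^{-2})u_A=2\Phi u_A+\cO_\cS(\ep^2),\qquad \ep^2\p_0^2u_A=-u_A+\cO_\cS(\ep^2),\label{res1}\\
|u_A|^2+|v_A|^2=2|A|^2+\cO_\cS(\ep^2),\qquad u_A\cdot\p_iv_A-v_A\cdot\p_iu_A=2J_i+\cO_\cS(\ep^2),\label{res2}\\
2\p_iu_A\cdot\p_ju_A=2\Re(\p_iA\cdot\p_j\overline A)+\Re\big(e^{-2it/\ep^2}q_{ij}\big),\label{res3}\\
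\Box k_*=-\Re\big(e^{-2it/\ep^2}q\big)+\cO_\cS(\ep^2),\qquad \p_0^lk_*=\cO_\cS(\ep^{2-l})\quad(l=0,1,2).\label{res4}
\end{gather}
\end{lemma}

\begin{proof}
For any smooth $B$ and any integer $m$,
\[
\Box\big(Be^{-imt/\ep^2}\big)=e^{-imt/\ep^2}\big(m^2\ep^{-2}+2im\p_t+\Delta-\ep^2\p_t^2\big)B .
\]
Taking $(m,B)=(1,A)$ and using \eqref{SP} gives the first identity in \eqref{res1}. Taking $(m,B)=(2,q)$ gives the first one in \eqref{res4}. The others follow directly from the definitions.
\end{proof}

The approximation of the gravitational wave is the solution $k_A$ of
\begin{equation}\label{kA}
\Box k_A=-\Sigma,\qquad (k_A,\p_0k_A)|_{t=0}=(f_3,f_4)-(k_*,\p_0k_*)|_{t=0}.
\end{equation}
Its data are bounded in $\cS$. We write $Y(\tau,x)=\jb{\tau+|x|}^{-1}\jb{\tau-|x|}^{-2}$.

\begin{lemma}\label{LkA}
For $t\in[0,T]$ and every $m$, the following hold.

{\rm(a)} $\|\p k_A\|_{H^m}+\|\p^2k_A\|_{H^m}\lesssim1$.

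{\rm(b)} $\p_0^2k_A=p+\ep\widetilde p$, where $|p|+|\nabla p|\lesssim Y$ and $\|\widetilde p\|_{H^m}\lesssim1$.

{\rm(c)} In $\cW$ we have $\p_t^lk_A=(4\pi r)^{-1}\p_t^l\ddot Q(t-\ep r)+\cO(\ep^2|\log\ep|)$ for $l=0,1$.
\end{lemma}

\begin{proof}
(a) The pair $y_1=k_A-I\Sigma$, $y_2=\p_0k_A$ satisfies
\[
\p_0y_1=y_2-\ep I\p_t\Sigma,\qquad \p_0y_2=\Delta y_1 .
\]
By \eqref{tools} and \eqref{decay}, the norm $\|(\nabla y_1,y_2)\|_{H^m}$ grows by $\cO(\ep)$ per unit of $\tau$. It therefore stays bounded for $\tau\le T/\ep$. The remaining derivative is $\p_0^2k_A=\Delta k_A+\Sigma$.

(b) Let $p$ be the free wave with the same data as $\p_0^2k_A$. These data are $\Delta k_A+\Sigma$ and $\Delta\p_0k_A+\ep\p_t\Sigma$ at $t=0$. They are $\cO(\jb x^{-4})$ together with all their derivatives. Kirchhoff's formula and \eqref{mean} give
\[
|p|+|\nabla p|\lesssim(1+\tau)M_\tau\jb\cdot^{-4}\lesssim Y .
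\]
The function $\widetilde p$ has zero data and solves $\Box\widetilde p=-\ep\p_t^2\Sigma$. Since $|\nabla|^{-1}\p_t^2\Sigma$ is bounded in $H^m$, Duhamel's formula bounds $\widetilde p$ in $H^m$.

(c) In $\cW$, both $r$ and $\tau-r$ are at least $t_0/\ep$. The free wave with the data \eqref{kA} depends only on their values in $|y|\ge\tau-r$. It is thus $\cO(\ep^N)$ for every $N$, and so is its time derivative. What remains of $k_A$ is $K[\Sigma]$, where
\[
K[S](t,x)=\int_{|x-y|\le\tau}\frac{S(t-\ep|x-y|,y)}{4\pi|x-y|}\,dy .
\]
We have $\p_tK[\Sigma]=K[\p_t\Sigma]+\ep^{-1}\tau M_\tau\Sigma(0)$, and the last term is $\cO(\ep^2)$ by \eqref{mean}.

Let $S=\Sigma$ or $S=\p_t\Sigma$. The region $|y|>t_0/2\ep$ contributes $\cO(\ep^4\tau^2)=\cO(\ep^2)$ to $K[S]$. It also contributes $\cO(\ep^2)$ to $r^{-1}\int S(t-\ep r,y)dy$. The ball $|y|\le t_0/2\ep$ lies in the domain of integration, and there $|x-y|\ge r/2$. In this ball, replacing $|x-y|$ by $r$ changes the integrand by $\cO(\ep^2|y|\jb y^{-4})$, whose integral is $\cO(\ep^2|\log\ep|)$. Lemma \ref{LSP} now gives (c).
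\end{proof}

\section{\textbf{The basic ideas}}

We want to compare $u$ with $u_A$, and $\ep^{-2}h^{ij}$ with $k_A$. The energy inequality for $\cL$ on $0\le\tau\le T/\ep$ costs a factor $\ep^{-1}$. The source $\Theta$ in \eqref{wave} has size one, so it cannot be treated as a perturbation. It has two large parts.

The first is the pressure $-\delta^{ij}L$, which oscillates at twice the frequency of the wave packet. It is nonresonant, and we remove it by a quadratic normal form. A second transformation removes the oscillating part of the remaining stress. As in \cite{LP}, only one component of the error is transformed, here the metric. The scalar error is left as it is. Its dangerous interactions with $h$, such as $\ep^2h^{00}\p_0^2u$, are absorbed by cubic terms in the energy.

The second large part is the density $2|A|^2$ in $\Theta^{00}$, which is resonant at frequency zero. In \cite{LP} such a resonance is offset by a factor in the nonlinearity that vanishes at wave number zero. Here the gauge condition supplies the factor, since it gives
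\[
\p_0^2h^{00}=\p_i\p_jh^{ij}.
\]
The equations for $h^{0\mu}$ thus become elliptic. Lottermoser \cite{Lo} used this reduction for the initial data, and we use it at all times.

These steps lead to the decomposition
\begin{equation}\label{errors}
u=u_A+\ep^2w,\qquad h^{ij}=\ep^2\big(\tfrac12\delta^{ij}|u|^2+k_*^{ij}+k_A^{ij}+\kappa^{ij}\big),
\end{equation}
and to a bound for
\[
\cR(t)=\|w\|_{H^s}+\ep\|\p w\|_{H^s}+\|\p\kappa\|_{H^s}.
\]
By \eqref{data} and \eqref{kA}, $\kappa$ has zero data and $\cR(0)\lesssim1$.

A bound for $\cR$ is a quantitative Newtonian limit, but it does not detect the wave. In $\cW$ the functions $k_A$ and $\p_tk_A$ have size $\ep$. Since $\p_t=\ep^{-1}\p_0$, we need $\p_0\kappa=o(\ep^2)$ there. The best energy bound that we obtain is $\p\kappa=\cO(\ep)$.

The gap is closed by the structure of $\Box\kappa$. By \eqref{parity}, it contains no term of order $\ep$. Its terms of order $\ep^2$ are, with one exception, products of a function that decays like $\jb y^{-2}$ and a function that is bounded in a Sobolev space. The decay always comes from the Newtonian solution, so no weighted estimate for the error is needed. The exception is the scattered initial burst, which meets the backward cone of a point of $\cW$ only far from the source. Integration over this cone gains a factor $\ep|\log\ep|$.

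\section{\textbf{The normal form transformation}}

Put $\xi^i=\fg^{i\alpha}\p_\alpha u=\p_iu-\ep h^{0i}v-\ep^2h^{ij}\p_ju$.

\begin{lemma}\label{Lnf}
If $(h,u)$ solves \eqref{KG}--\eqref{wave}, then the errors in \eqref{errors} satisfy
\begin{align}
\big(\cL-\ep^{-2}\sqrt{|g|}\big)w&=F_0,\label{eqw}\\
\cL\kappa&=-F_1-F_2+\ep^2h^{\alpha\beta}\p_\alpha\p_\beta k_A,\label{eqk}
\end{align}
where
\begin{align*}
F_0&=-\ep^{-2}\big(\cL-\ep^{-2}\sqrt{|g|}\big)u_A,\\
F_1^{ij}&=2\big(\xi^i\cdot\xi^j-\p_iu_A\cdot\p_ju_A\big)+h^{ij}L+\Lambda^{ij}-\Lambda_{\rm ev}^{ij}(-4\nabla\Phi,0,0),\\
F_2&=\cL k_*+\Re\big(e^{-2it/\ep^2}q\big).
\end{align*}
\end{lemma}

\begin{proof}
Equation \eqref{eqw} is immediate. By \eqref{KG} we have the exact identity $\cL(\frac12|u|^2)=\ep^{-2}L$. Since $\fg^{ij}-\delta^{ij}=-\ep^2h^{ij}$, equation \eqref{wave} yields
\[
\cL\big(\ep^{-2}h^{ij}-\tfrac12\delta^{ij}|u|^2\big)=-2\xi^i\cdot\xi^j-h^{ij}L-\Lambda^{ij}.
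\]
By \eqref{Lev} and \eqref{res3}, the right-hand side equals $-F_1-\Sigma-\Re(e^{-2it/\ep^2}q)$. Subtracting $\cL k_*$ and $\cL k_A=-\Sigma-\ep^2h^{\alpha\beta}\p_\alpha\p_\beta k_A$ gives \eqref{eqk}.
\end{proof}

Next we treat the resonant components. Condition \eqref{gauge} gives
\begin{equation}\label{subst}
\p_0h^{0\mu}=-\p_jh^{j\mu},\qquad \p_0^2h^{0\mu}=-\p_j\p_0h^{j\mu}.
\end{equation}
We use \eqref{subst} to eliminate all time derivatives of $h^{0\nu}$ from the $0\mu$ components of \eqref{wave}. The result is
\begin{equation}\label{ell}
\begin{aligned}
h^{00}&=I\big(|u|^2+|v|^2+\ep^2|\nabla u|^2-\p_i\p_jh^{ij}\big)+\ep^2N^0,\\
h^{0i}&=I\big(\p_j\p_0h^{ij}-2\ep v\cdot\p_iu\big)+\ep^2N^i,
\end{aligned}
\end{equation}
where
\[
N^\mu=I\big(\Lambda^{0\mu}-h^{\alpha\beta}\p_\alpha\p_\beta h^{0\mu}+\ep^{-2}(\Theta^{0\mu}-\Theta^{0\mu}|_{\fg=\eta})\big).
\]
After the substitution, each second order term has the form $h\nabla\p h=\nabla(h\,\p h)-\nabla h\,\p h$. Every other term contains two factors from $\p h$, or two factors from $(u,\ep\p u)$, and so lies in $L^1$. If $\ep^2\|\p h\|_{H^s}$ is small, \eqref{tools} therefore gives
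\begin{equation}\label{N}
\|N\|_{X^{s+1}}\lesssim\|\p h\|_{H^s}^2+\|\p h\|_{H^s}\|(u,\ep\p u)\|_{H^s}^2 .
\end{equation}
In the same way, $N$ is Lipschitz on bounded sets, uniformly in $\ep$. Both statements also hold with $s+1$ in place of $s$.

\begin{lemma}\label{Ldata}
For small $\ep$, the data \eqref{data} can be completed so that $\|\p h(0)\|_{H^{s+1}}\lesssim1$ and so that the local solution of \eqref{KG}--\eqref{wave} satisfies \eqref{gauge}. This solution solves \eqref{EKG}. It can be continued as long as $\ep^2\|\p h\|_{H^s}$ stays small and $\|(u,\ep\p u)\|_{H^s}$ stays bounded.
\end{lemma}

\begin{proof}
At $t=0$, the functions $u,v,h^{ij},\p_0h^{ij}$ are given and bounded in $\cS$. Then \eqref{ell} is a fixed point equation for $h^{0\mu}\in X^{s+2}$. Its right-hand side is a bounded term plus a map with Lipschitz constant $\cO(\ep^2)$ on bounded sets, so the contraction principle solves it. We define $\p_0h^{0\mu}(0)$ by \eqref{subst}.

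Let $h_\sharp$ be a time-independent mollification of $h(0)$. For fixed $\ep$, the pair $(h-h_\sharp,u)$ obeys a system of quasilinear wave equations with data in $H^{s+2}\times H^{s+1}$. Local existence and the continuation criterion are standard \cite{HKM}.

The vector $C^\mu=\p_\nu h^{\mu\nu}$ vanishes at $t=0$. The $0\mu$ components of \eqref{wave} determine $\p_0^2h^{0\mu}(0)$ uniquely, and \eqref{ell} says that the value in \eqref{subst} satisfies them. Hence $\p_0C^\mu(0)=0$. By the classical argument of \cite{CB}, the Bianchi identity and \eqref{KG} give a linear homogeneous wave system for $C^\mu$. Thus $C^\mu\equiv0$.
\end{proof}

The whole metric is now controlled by $\cR$.

\begin{lemma}\label{Lmetric}
Assume that at some time $t\in[0,T]$
\begin{equation}\label{boot}
\ep\cR\le1,\qquad \ep\|\p h\|_{H^s}\le1 .
\end{equation}
Then, for small $\ep$, we have $\|(u,v,\nabla u)\|_{H^s}+\|\p h\|_{H^s}\lesssim1$ and
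\begin{equation}\label{metric}
\begin{aligned}
\big\|\big(h^{00}+4\Phi,\ h^{0i}-\ep\beta_i,\ h^{ij}\big)\big\|_{X^{s+1}}&\lesssim\ep^2(1+\cR),\\
\big\|\big(\p_0h^{00}+\ep\operatorname{div}\beta,\ \p_0h^{0i},\ \p_0h^{ij}-\ep\delta^{ij}u_A\cdot v_A\big)\big\|_{H^s}&\lesssim\ep^2(1+\cR).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We have $\|(u-u_A,v-v_A)\|_{H^s}\le2\ep^2\cR$ and $\|\nabla(u-u_A)\|_{H^s}\le\ep\cR$. This proves the bound for $(u,v,\nabla u)$. By \eqref{errors},
\[
\p_0h^{ij}=\ep\delta^{ij}u\cdot v+\ep^2\p_0(k_*+k_A+\kappa)^{ij}.
\]
The claims for $h^{ij}$ and $\p_0h^{ij}$ thus follow from \eqref{res4} and Lemma \ref{LkA}(a).

By \eqref{N} and \eqref{boot}, $\ep^2N$ is bounded in $X^{s+1}$. Then \eqref{ell} and \eqref{subst} give $\|\p h\|_{H^s}\lesssim1$. Using \eqref{N} again, we find that $N$ itself is bounded. Hence, up to errors $\cO(\ep^2(1+\cR))$ in $X^{s+1}$, the right-hand sides of \eqref{ell} are
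\[
I\big(|u_A|^2+|v_A|^2\big)\qquad\text{and}\qquad \ep I\big(\p_i(u_A\cdot v_A)-2v_A\cdot\p_iu_A\big).
\]
By \eqref{res2}, these equal $-4\Phi$ and $\ep\beta_i$ up to $\cO(\ep^2)$. The claims for $\p_0h^{0\mu}$ follow from \eqref{subst}.
\end{proof}

\section{\textbf{The error estimates}}

\subsection{Estimates in Sobolev norms}
Let
\[
e[f]=\frac12\int_{\R^3}\big((1+\ep^2h^{00})|\p_0f|^2+\fg^{ij}\p_if\cdot\p_jf\big)dx .
\]
We define the energy
\[
\mathcal E=\sum_{|a|\le s}\Big(e[\nabla^a\kappa]+\ep^2e[\nabla^aw]+\frac12\int_{\R^3}\sqrt{|g|}\,|\nabla^aw|^2dx\Big).
\]
Under \eqref{boot} it is equivalent to $\cR^2$.

\begin{proposition}\label{Penergy}
For small $\ep$ the solution exists on $[0,T]$, and there
\begin{equation}\label{energy}
\cR\lesssim1,\qquad \|\p\kappa\|_{H^{s-1}}+\|\p^2\kappa\|_{H^{s-2}}\lesssim\ep .
\end{equation}
\end{proposition}

\begin{proof}
We work on an interval on which \eqref{boot} holds, so that Lemma \ref{Lmetric} applies.

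\emph{Step 1: linear estimates.} By \eqref{gauge} we have $\cL=\p_\alpha\fg^{\alpha\beta}\p_\beta$. Integration by parts gives
\begin{equation}\label{ident}
\frac d{dt}e[f]=-\frac1\ep\int\p_0f\cdot\cL f\,dx-\frac\ep2\int\p_0h^{\alpha\beta}\p_\alpha f\cdot\p_\beta f\,dx .
\end{equation}
Let $l\in\{s-1,s\}$. Solving for $\p_0^2\kappa$ in $\cL\kappa$, we obtain
\begin{equation}\label{second}
\|\p^2\kappa\|_{H^{l-1}}\lesssim\|\p\kappa\|_{H^l}+\|\cL\kappa\|_{H^{l-1}} .
\end{equation}
We have $\cL\nabla^a\kappa=\nabla^a\cL\kappa+\ep^2[\nabla^a,h^{\alpha\beta}]\p_\alpha\p_\beta\kappa$. So \eqref{tools}, \eqref{ident} and \eqref{second} yield
\begin{equation}\label{link}
\frac d{dt}\sum_{|a|\le l}e[\nabla^a\kappa]\lesssim\|\p\kappa\|_{H^l}\big(\|\p\kappa\|_{H^l}+\ep^{-1}\|\cL\kappa\|_{H^l}\big).
\end{equation}

For $f=\nabla^aw$ with $|a|\le s$, we use \eqref{ident} and $\p_0\sqrt{|g|}=\cO(\ep^2)$ to find
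\[
\frac d{dt}\Big(\ep^2e[f]+\frac12\int\sqrt{|g|}\,|f|^2dx\Big)=-\int\ep\p_0f\cdot\big(\cL-\ep^{-2}\sqrt{|g|}\big)f\,dx+\cO(\ep\cR^2).
\]
Here
\[
\big(\cL-\ep^{-2}\sqrt{|g|}\big)f=\nabla^aF_0+\ep^2[\nabla^a,h^{\alpha\beta}]\p_\alpha\p_\beta w+\ep^{-2}\big[\nabla^a,\sqrt{|g|}\big]w .
\]
Equation \eqref{eqw} gives $\ep^2\|\p^2w\|_{H^{s-1}}\lesssim\cR+\ep^2\|F_0\|_{H^{s-1}}$. By \eqref{tools} and \eqref{det}, the two commutators are thus $\cO(\cR+\|F_0\|_{H^s})$ in $L^2$. Together with \eqref{link}, this proves
\begin{equation}\label{dE}
\frac d{dt}\mathcal E\lesssim\cR\big(\cR+\|F_0\|_{H^s}+\ep^{-1}\|\cL\kappa\|_{H^s}\big).
\end{equation}

\emph{Step 2: the sources.} By \eqref{det} and \eqref{res1},
\[
-\ep^2F_0=\tfrac12\big(4\Phi+h^{00}+h^{mm}\big)u_A-2\ep h^{0i}\p_iv_A+\cO(\ep^2)\qquad\text{in }H^s .
\]
Hence $\|F_0\|_{H^s}\lesssim1+\cR$ by \eqref{metric}. Next,
\begin{equation}\label{xi}
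\xi^i-\p_iu_A=\ep^2\p_iw-\ep h^{0i}v-\ep^2h^{ij}\p_ju
\end{equation}
is $\cO(\ep(1+\cR))$ in $H^s$. By \eqref{metric}, the same bound holds for $h^{ij}L$, $\p h_{\rm odd}$ and $\p h_{\rm ev}-(-4\nabla\Phi,0,0)$. Since $H^s$ is an algebra, \eqref{parity} gives $\|F_1\|_{H^s}\lesssim\ep(1+\cR)$. The other two terms in \eqref{eqk} are $\cO(\ep^2)$ in $H^s$, by \eqref{res4} and Lemma \ref{LkA}(a).

Now \eqref{dE} becomes $\frac d{dt}\mathcal E\lesssim1+\mathcal E$, and Gronwall's inequality gives $\cR\lesssim1$. For small $\ep$, this bound and Lemma \ref{Lmetric} strictly improve \eqref{boot}. By continuity and Lemma \ref{Ldata}, the solution exists and satisfies these bounds on all of $[0,T]$.

\emph{Step 3: the improved bound.} Since $\cR\lesssim1$, we have $h^{0i}=\cO(\ep)$ in $X^{s+1}$. So \eqref{xi} is $\cO(\ep^2)$ in $H^{s-1}$. The functions $h^{ij}L$ and $\p h_{\rm ev}-(-4\nabla\Phi,0,0)$ are $\cO(\ep^2)$ in $H^s$. The function $\p h_{\rm odd}$ is only $\cO(\ep)$, but it enters \eqref{parity} quadratically or with a factor $\ep^2$. Therefore $\|\cL\kappa\|_{H^{s-1}}\lesssim\ep^2$. As $\kappa$ has zero data, \eqref{link} and \eqref{second} with $l=s-1$ complete the proof.
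\end{proof}

\subsection{Estimates in the wave zone}
The backward light cone of $\eta$ from a point of $\cW$, cut off at $t=0$, lies in the region
\[
\mathcal D=\{(t,y):\ 0\le t\le T,\ |y|\le2T/\ep\}.
\]
In this region $\ep\lesssim\jb y^{-1}$.

\begin{lemma}\label{Lsource}
There is a function $Z\ge0$ with $\sup_{t\le T}\|Z(t)\|_{H^1\cap L^\infty}\lesssim1$ such that, in $\mathcal D$,
\begin{equation}\label{majorant}
|\Box\kappa|+|\nabla\Box\kappa|\lesssim\ep^2\jb y^{-2}Z+\ep^2\jb y^{-1}Y .
\end{equation}
\end{lemma}

\begin{proof}
Consider the functions
\[
w,\quad\nabla w,\quad\ep\p_0w,\quad\nabla\p k_A,\quad\widetilde p,\quad\ep^{-1}\p^2\kappa,
\]
together with $\ep^{-2}$ times the gradients of the entries in the first line of \eqref{metric}, and $\ep^{-2}$ times the entries in its second line. By Proposition \ref{Penergy} and Lemmas \ref{LkA} and \ref{Lmetric}, all of them are bounded in $H^4$. Let $Z$ be the sum of $\jb y^{-2}$, their absolute values, and the absolute values of their first spatial derivatives. Then $Z$ is bounded in $H^1\cap L^\infty$.

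Write $|f|_1=|f|+|\nabla f|$. In $\mathcal D$ we have $\ep^2Z\lesssim\jb y^{-2}\le Z$. From \eqref{decay}, \eqref{metric}, \eqref{xi} and $X^{s+1}\subset W^{1,\infty}$ we get
\begin{gather}
|h^{00}|_1\lesssim\jb y^{-1},\qquad|h^{0i}|_1\lesssim\ep\jb y^{-1},\qquad|h^{ij}|_1\lesssim\ep^2,\qquad|(u,v,\nabla u,\p h)|_1\lesssim\jb y^{-2},\label{point}\\
|\xi^i-\p_iu_A|_1+|\p h_{\rm ev}-(-4\nabla\Phi,0,0)|_1\lesssim\ep^2Z,\qquad|\p h_{\rm odd}|_1\lesssim\ep\jb y^{-2}+\ep^2Z .\notag
\end{gather}
We insert these bounds in the definition of $F_1$ and use \eqref{parity}. Each term is then bounded by $\ep^2\jb y^{-2}Z$, by $\ep^2\jb y^{-4}$ or by $\ep^4Z^2$. Hence $|F_1|_1\lesssim\ep^2\jb y^{-2}Z$. By \eqref{res4}, $F_2$ obeys the same bound.

With $k=k_A+\kappa$, equation \eqref{eqk} reads
\[
\Box\kappa=-F_1-F_2+\ep^2\big(h^{00}\p_0^2k+2h^{0i}\p_i\p_0k+h^{ij}\p_i\p_jk\big).
\]
Lemma \ref{LkA}(b) gives $|\p_0^2k|_1\lesssim Y+\ep Z$, and we also have $|\nabla\p k|_1\lesssim Z$. By \eqref{point}, the bracket and its gradient are bounded by
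\[
\jb y^{-1}(Y+\ep Z)+\ep\jb y^{-1}Z+\ep^2Z\lesssim\jb y^{-1}Y+\jb y^{-2}Z.\qedhere
\]
\end{proof}

\begin{proposition}\label{Pzone}
In $\cW$ we have $|\kappa|+|\p_0\kappa|\lesssim\ep^3|\log\ep|$.
\end{proposition}

\begin{proof}
We regard all functions as functions of $(\tau,x)$. Since $\kappa$ has zero data,
\[
\kappa(\tau,x)=-\int_0^\tau(\tau-\tau')M_{\tau-\tau'}\big[\Box\kappa(\tau')\big](x)\,d\tau' .
\]
Differentiation in $\tau$ falls only on the factor $\tau-\tau'$ and on the radius of the sphere. Hence
\begin{equation}\label{cone}
|\kappa|+|\p_0\kappa|\lesssim\int_0^\tau(1+\sigma)M_\sigma\big[|\Box\kappa|_1(\tau-\sigma)\big](x)\,d\sigma .
\end{equation}
We insert \eqref{majorant} and treat its two terms in turn.

For the first term, integration along rays from $x$ gives
\[
4\pi\sigma^2M_\sigma[Z^2](x)\le2\int_{|y-x|\ge\sigma}Z|\nabla Z|\,dy\lesssim1 .
\]
As $Z$ is also bounded, $(1+\sigma)^2M_\sigma[Z^2]\lesssim1$ for all $\sigma$. The Cauchy-Schwarz inequality and \eqref{mean} yield
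\[
\int_0^\tau(1+\sigma)M_\sigma\big[\jb\cdot^{-2}Z\big]d\sigma\lesssim\int_0^{T/\ep}\frac{d\sigma}{\jb{\sigma-r}\jb{\sigma+r}}\lesssim\ep|\log\ep|,
\]
because $t_0/\ep\le r\le T/\ep$.

For the second term, let first $\sigma\le1$. Then $|y|\ge r-1$ on the sphere, and $\jb y^{-1}Y\lesssim\ep^2$. For $\sigma\ge1$ we use \eqref{mean}. On the range of integration we have $\lambda\ge\sigma-r$, so that $\tau-\sigma+\lambda\ge\tau-r\ge t_0/\ep$. Therefore
\[
\sigma M_\sigma\big[\jb\cdot^{-1}Y(\tau-\sigma)\big](x)\le\frac1{2r}\int_{|r-\sigma|}^{r+\sigma}\frac{d\lambda}{\jb{\tau-\sigma+\lambda}\jb{\tau-\sigma-\lambda}^2}\lesssim\ep^2 .
\]
The integral over $0\le\sigma\le T/\ep$ is $\cO(\ep)$. Both terms carry the factor $\ep^2$ from \eqref{majorant}, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence follows from Lemma \ref{Ldata} and Proposition \ref{Penergy}. By \eqref{errors},
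\[
\delta^{ij}-\fg^{ij}=\ep^4\big(\tfrac12\delta^{ij}|u|^2+k_*^{ij}+k_A^{ij}+\kappa^{ij}\big).
\]
In $\cW$ we have $|u|+|v|\lesssim\ep^2$ by \eqref{point}. So $|u|^2$ and $\p_t|u|^2=2\ep^{-2}u\cdot v$ are $\cO(\ep^2)$. The functions $k_*$ and $\p_tk_*$ are bounded in $\cS$, and hence are $\cO(\ep^2)$ in $\cW$. By Proposition \ref{Pzone}, $\kappa$ and $\p_t\kappa=\ep^{-1}\p_0\kappa$ are $\cO(\ep^2|\log\ep|)$. Since $2G=1/4\pi$, Lemma \ref{LkA}(c) gives \eqref{mainest}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use the variables $(t,X)$ with $X=\ep x$, and put $\gamma^{\mu\nu}=\ep^2h^{\mu\nu}$. By \eqref{point}, $\gamma$ and its first derivatives in $(t,X)$ are $\cO(\ep^3)$ in $\cW$. Hence, up to errors that are $\cO(\ep^6)$ together with their first derivatives,
\begin{equation}\label{lin}
g_{00}=-1+\tfrac12(\gamma^{00}+\gamma^{mm}),\qquad g_{0i}=-\gamma^{0i},\qquad g_{ij}=\gamma^{ij}+\big(1+\tfrac12\gamma^{00}-\tfrac12\gamma^{mm}\big)\delta_{ij}.
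\end{equation}

(a) The $TT$ projection annihilates $\delta_{ij}$, so the first formula follows from \eqref{mainest}. The second follows from the first and from the identity $\int_{\mathbb S^2}|S^{TT}|^2d\omega=\frac{8\pi}5|S^\circ|^2$.

(b) From here on $\p_i$ denotes $\p/\p X_i$. The terms of the curvature that are quadratic in the Christoffel symbols are negligible, and
\[
\ep^{-2}R_{0i0j}=-\tfrac12\big(\p_t^2g_{ij}+\p_i\p_jg_{00}-\p_t\p_ig_{0j}-\p_t\p_jg_{0i}\big)+\cO(\ep^6).
\]
We apply $\p_t^2$, insert \eqref{lin}, and use $\p_t\gamma^{0i}=-\p_m\gamma^{im}$ and $\p_t^2\gamma^{00}=\p_l\p_m\gamma^{lm}$. This gives $\ep^{-2}\p_t^2R_{0i0j}=-\frac12(\mathcal T\gamma)_{ij}+\cO(\ep^6)$ in the sense of distributions, where
\begin{align*}
(\mathcal T\gamma)_{ij}={}&\p_t^4\gamma^{ij}-\p_t^2\big(\p_i\p_m\gamma^{mj}+\p_j\p_m\gamma^{mi}\big)\\
&+\tfrac12\big(\p_i\p_j+\delta_{ij}\p_t^2\big)\p_l\p_m\gamma^{lm}+\tfrac12\big(\p_i\p_j-\delta_{ij}\p_t^2\big)\p_t^2\gamma^{mm}.
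\end{align*}
Only the spatial components of $\gamma$ occur. By \eqref{mainest}, $\ep^{-5}\gamma^{ij}$ converges uniformly to $\Gamma^{ij}=2G\ddot Q_{ij}(t-|X|)/|X|$. The limit in (b) is therefore $-\frac12\mathcal T\Gamma$. Its part with coefficients of degree $-1$ is obtained by replacing each $\p_i$ with $-(X_i/|X|)\p_t$. This turns $\mathcal T\Gamma$ into $\p_t^4\Gamma^{TT}$, which is the stated leading term.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLZ} W. Bao, Y. Lu and Z. Zheng, Optimal convergence rates of the Klein-Gordon-Schr\"odinger system in the nonrelativistic limit, arXiv:2607.28963.

\bibitem{BKRR} S. Bauer, M. Kunze, G. Rein and A. D. Rendall, Multipole radiation in a collisionless gas coupled to electromagnetism or scalar gravitation, Comm. Math. Phys. 266 (2006), 267--288.

\bibitem{BMS} P. Bechouche, N. J. Mauser and S. Selberg, Nonrelativistic limit of Klein-Gordon-Maxwell to Schr\"odinger-Poisson, Amer. J. Math. 126 (2004), 31--64.

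\bibitem{Bl} L. Blanchet, Gravitational radiation from post-Newtonian sources and inspiralling compact binaries, Living Rev. Relativ. 17 (2014), 2.

\bibitem{Da} T. Damour, Gravitational radiation reaction in the binary pulsar and the quadrupole-formula controversy, Phys. Rev. Lett. 51 (1983), 1019--1021.

\bibitem{Du} W.-P. D\"ull, Justification of the nonlinear Schr\"odinger approximation for a quasilinear Klein-Gordon equation, Comm. Math. Phys. 355 (2017), 1189--1207.

\bibitem{ERGH} J. Ehlers, A. Rosenblum, J. N. Goldberg and P. Havas, Comments on gravitational radiation damping and energy loss in binary systems, Astrophys. J. 208 (1976), L77--L81.

\bibitem{Ei} A. Einstein, \"Uber Gravitationswellen, Sitzungsber. Preuss. Akad. Wiss. Berlin (1918), 154--167.

\bibitem{CB} Y. Four\`es-Bruhat, Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires, Acta Math. 88 (1952), 141--225.

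\bibitem{FS} T. Futamase and B. F. Schutz, Gravitational radiation and the validity of the far-zone quadrupole formula in the Newtonian limit of general relativity, Phys. Rev. D 32 (1985), 2557--2565.

\bibitem{GV} J. Ginibre and G. Velo, On a class of non linear Schr\"odinger equations with non local interaction, Math. Z. 170 (1980), 109--136.

\bibitem{GG} D. Giulini and A. Gro{\ss}ardt, The Schr\"odinger-Newton equation as a non-relativistic limit of self-gravitating Klein-Gordon and Dirac fields, Class. Quantum Grav. 29 (2012), 215010.

\bibitem{HKM} T. J. R. Hughes, T. Kato and J. E. Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, Arch. Rational Mech. Anal. 63 (1977), 273--294.

\bibitem{HITW} J. K. Hunter, M. Ifrim, D. Tataru and T. K. Wong, Long time solutions for a Burgers-Hilbert equation via a modified energy method, Proc. Amer. Math. Soc. 143 (2015), 3407--3412.

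\bibitem{IP} A. D. Ionescu and B. Pausader, The Einstein-Klein-Gordon Coupled System: Global Stability of the Minkowski Solution, Ann. of Math. Stud. 213, Princeton University Press, 2022.

\bibitem{Is} R. A. Isaacson, Gravitational radiation in the limit of high frequency. II, Phys. Rev. 166 (1968), 1272--1280.

\bibitem{Jo} F. John, Blow-up of solutions of nonlinear wave equations in three space dimensions, Manuscripta Math. 28 (1979), 235--268.

\bibitem{LL} L. D. Landau and E. M. Lifshitz, The Classical Theory of Fields, 4th ed., Pergamon Press, 1975.

\bibitem{LM} P. G. LeFloch and Y. Ma, The global nonlinear stability of Minkowski space for self-gravitating massive fields, Comm. Math. Phys. 346 (2016), 603--665.

\bibitem{LP} H. Liu and X. Pu, Justification of the NLS approximation for the Euler-Poisson equation, Comm. Math. Phys. 371 (2019), 357--398.

\bibitem{Lo} M. Lottermoser, A convergent post-Newtonian approximation for the constraint equations in general relativity, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 57 (1992), 279--317.

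\bibitem{MN} N. Masmoudi and K. Nakanishi, Nonrelativistic limit from Maxwell-Klein-Gordon and Maxwell-Dirac to Poisson-Schr\"odinger, Int. Math. Res. Not. (2003), 697--734.

\bibitem{O1} T. A. Oliynyk, The Newtonian limit for perfect fluids, Comm. Math. Phys. 276 (2007), 131--188.

\bibitem{O2} T. A. Oliynyk, Post-Newtonian expansions for perfect fluids, Comm. Math. Phys. 288 (2009), 847--886.

\bibitem{Re} A. D. Rendall, The Newtonian limit for asymptotically flat solutions of the Vlasov-Einstein system, Comm. Math. Phys. 163 (1994), 89--112.

\bibitem{RB} R. Ruffini and S. Bonazzola, Systems of self-gravitating particles in general relativity and the concept of an equation of state, Phys. Rev. 187 (1969), 1767--1783.

\bibitem{Sc} G. Schneider, Justification of modulation equations for hyperbolic systems via normal forms, NoDEA Nonlinear Differential Equations Appl. 5 (1998), 69--82.

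\bibitem{Sh} J. Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations, Comm. Pure Appl. Math. 38 (1985), 685--696.

\bibitem{Wi} J. Winicour, The quadrupole radiation formula, Gen. Relativity Gravitation 19 (1987), 281--287.

\end{thebibliography}
\end{document}
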